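\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\eps{\varepsilon}
\newcommand\p{\partial}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\cD{\mathcal D}
\newcommand\cM{\mathcal M}
\newcommand\cR{\mathcal R}
\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}
\newcommand\cX{\mathcal X}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}

\title[Strong instability of small gravity water waves]{Small-amplitude gravity water waves\\ are strongly unstable in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
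We prove that the three-dimensional irrotational gravity water-wave equations, on any rectangular torus and at any depth, have smooth solutions that start arbitrarily small in a high Sobolev norm and become arbitrarily large in that norm. For almost every depth this happens within distance $\eps^A$ of the Stokes wave of small amplitude $\eps$, for any given $A$.

\medskip
\noindent{\bf Keywords:} gravity water waves; Stokes waves; transverse instability; growth of Sobolev norms; Stokes drift; Birkhoff normal form.

\medskip
\noindent{\bf 2020 MSC:} 76B15, 35B35, 35Q35, 37K45, 37K55.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time fate of small smooth solutions to the water-wave equations. For the equations and their Cauchy theory the reader may consult \cite{Lannes}. Throughout, the fluid is three-dimensional, inviscid, incompressible and irrotational. It lies over a flat bottom or is infinitely deep, gravity is the only restoring force, and solutions are periodic in both horizontal directions.

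Much is known about the instability of the simplest such solutions, the planar traveling waves of Stokes. Their unstable spectrum under longitudinal perturbations is studied in \cite{BM,BMV,HY}. Jiao, Rodrigues, Sun and Yang \cite{JRSY} proved that at every finite depth all small Stokes waves are spectrally unstable under three-dimensional perturbations; see also \cite{CNS} and, for deep water, \cite{BMR}. At the nonlinear level, Chen and Su \cite{ChenSu} obtained an orbital instability in two-dimensional deep water. These works describe how a solution begins to leave the wave, and the deviations they reach remain small. The authors of \cite{JRSY} ask for a nonlinear instability, and stress that it should not be an effect of space modulations of the wave.

The theory of weak turbulence \cite{ZF} predicts much more, namely that small gravity waves send energy to ever smaller scales. Following Bourgain \cite{Bourgain}, such a transfer is measured by the growth of high Sobolev norms. A state is called \emph{strongly unstable} \cite{Hani} when small perturbations of it become very large in such a norm. For the cubic Schr\"odinger equation on the two-dimensional torus, the strong instability of the zero solution is the theorem of \cite{CKSTT}, quantified in \cite{GK}. A quasilinear model is treated in \cite{MM}. The result closest to ours is \cite{LMMT}, which concerns two-dimensional gravity waves and relies on a nonzero constant vorticity. To our knowledge no result of this kind was available for the irrotational equations.

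We state our result informally here. The precise version is Theorem~\ref{th:final}.

\begin{theorem}\label{th:main}
\leavevmode
\begin{enumerate}
\item On every rectangular torus and at every depth, finite or infinite, the state of rest is strongly unstable. Given $\theta>0$, there is $c>0$ such that, for large $s$ and small $\eps$, some smooth datum of size $O(\eps)$ in $H^{s+\frac12}$ reaches size $\eps^{-cs}$ in $H^s$ by time $\eps^{-2-\theta}$.
\item Fix a wavelength. For almost every finite depth, every $A\ge1$, all large $s$ and all small $\eps$, some smooth doubly periodic datum within distance $\eps^A$ in $H^{s+\frac12}$ of the Stokes wave of amplitude $\eps$ reaches size $\eps^{-A}$ in $H^s$.
\end{enumerate}
\end{theorem}

Some comments on the nature of this instability are in order.
\begin{enumerate}
\item Norms are those of the pair formed by the elevation and the surface potential. The norm propagated by the Cauchy theory \cite{ABZ} lies between those of $H^s\times H^s$ and $H^{s+\frac12}\times H^{s+\frac12}$. It is therefore small at first and large later, so the growth is not caused by an ill-adapted choice of norm.
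\item The solutions are $C^\infty$ and their low Sobolev norms stay small throughout. What grows is the high-frequency content of the solution.
\item In deep water, small periodic solutions obey uniform Sobolev bounds for times of order $\eps^{-2}$ \cite{Zheng}. So the exponent $2$ in part~(1) cannot be lowered there.
\item The $H^s$ norm changes at most by a constant factor under changes of horizontal variables that are close to a translation in $H^{s+1}$. So the growth in part~(2) cannot be absorbed by space modulations.
\item Part~(2) holds for a wide class of small planar waves, steady or not; see Definition~\ref{d:family}. Its perturbation is smaller than any prescribed power of the amplitude, but it is not arbitrarily small at fixed amplitude.
\end{enumerate}

We now outline the proof. The instability of \cite{JRSY} comes from a double eigenvalue with indefinite Krein signature. We use instead the double eigenvalue carried by two mirror wave vectors $(\kappa,\pm\ell)$. Its signature is definite, so it is harmless for the spectrum. However, two such waves give the surface particles a mean drift that is steady and depends on the transverse variable, a fact familiar from models of Langmuir circulations \cite{CL}. The surface is thus sheared. A very short ripple is carried by the surface particles and conserves its wave action \cite{BG}. The shear raises its frequency, and with it the Sobolev norms. Short-wave arguments of this type are classical for the Euler equations \cite{FV}, and growth through an effective transport is also the mechanism of \cite{MM,LMMT}.

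The difficulty is that the shear is extremely slow. A pair of amplitude $\delta=\eps^A$ must be followed for a time longer than $\delta^{-2}$, far beyond the lifespan that energy estimates provide for this quasilinear system. We argue by contradiction, as is often done in the study of small-scale creation in fluids (see for instance \cite{DEJ}). If no growth occurs, we are given a bound in $H^s$ for the whole time interval. This bound reduces the equations, up to negligible errors, to a Hamiltonian system whose dimension is a tiny negative power of $\eps$. Losses of derivatives are then harmless, and an elementary Birkhoff normal form, performed jointly for waves and particles, shows that the drift persists. A virial identity converts the drift into a large distortion of the surface flow, whatever the underlying planar wave does. Finally the ripple converts the distortion into growth, which is the desired contradiction.

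Several questions are left open.
\begin{enumerate}
\item Is there a single solution whose Sobolev norm is unbounded? Is a Stokes wave of fixed amplitude strongly unstable under arbitrarily small perturbations?
\item Does part~(2) hold at the exceptional depths and in deep water?
\item Does part~(1) hold for two-dimensional irrotational flows? In deep water this would require times at least of order $\eps^{-3}$ \cite{BFP}.
\end{enumerate}

Section~\ref{s:background} collects standard material. In Section~\ref{s:nf} we build the normal form and compute the drift. Section~\ref{s:growth} contains the precise statement and its proof.

\section{Preliminary background}\label{s:background}

\subsection{The water wave equations}

We normalize gravity to $1$ and write $X=(x,y)$ for the horizontal variable. The mean depth is $h\in(0,\infty]$, with the convention $\tanh(\infty)=1$. The unknown $U=(\eta,\psi)$ consists of the elevation and the trace of the velocity potential on the surface. It solves
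\begin{equation}\label{e:ww}
\p_t\eta=G[\eta]\psi,\qquad
\p_t\psi=-\eta-\frac12|\nabla\psi|^2+\frac{(G[\eta]\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)},
\end{equation}
where $G[\eta]$ is the Dirichlet--Neumann operator. We abbreviate \eqref{e:ww} as $\p_tU=\cX(U)$. The vertical and horizontal velocities at the surface are
\[
B=\frac{G[\eta]\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta .
\]
We set $D_t=\p_t+V\cdot\nabla$.

Functions are periodic, with Fourier frequencies in a lattice $\Lambda$ invariant under the reflection $(k_1,k_2)\mapsto(k_1,-k_2)$, and $\langle f\rangle$ denotes the mean value of $f$. We take $\langle\eta\rangle=0$, which is preserved in time, and consider $\psi$ modulo constants. We write
\[
\|f\|_s^2=\sum_{k\ne0}|k|^{2s}|\hat f_k|^2,\qquad \|U\|_s^2=\|\eta\|_s^2+\|\psi\|_s^2,
\]
and denote by $\Pi_N$ the projector on frequencies $0<|k|\le N$. The system commutes with translations and with $y\mapsto-y$. It is Hamiltonian, with conserved energy $H=\frac12\langle\psi\,G[\eta]\psi+\eta^2\rangle$.

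We use three classical facts. Some of the references are written on $\R^2$, and their proofs apply unchanged on a torus. There are a half-integer $r\ge11/2$ and $\rho>0$ such that the following hold.
\begin{enumerate}
\item[(F1)] For $r'\in\{r-1,r\}$, the map $\eta\mapsto G[\eta]$ is analytic from a neighborhood of $0$ in $H^{r'}$ to $\mathcal L(H^{r'},H^{r'-1})$. One has $G[0]=|D|\tanh(h|D|)$ and
\[
\mathrm dG[\eta](u)\psi=-G[\eta](Bu)-\Div(Vu).
\]
For $\|\eta\|_r\le\rho$, $\langle\psi\,G[\eta]\psi\rangle$ is uniformly equivalent to $\|\psi\|_{1/2}^2$. See \cite[Chapter~3 and Appendix~A]{Lannes} and, for infinite depth, \cite{BMVan}.
\item[(F2)] Each $C^\infty$ datum with $\|U\|_r\le\rho$ generates a unique $C^\infty$ solution on a time interval whose length is bounded below independently of the datum. See \cite{Wu,Lannes,ABZ}, and \cite{dP,WZ} for the propagation of higher regularity.
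\item[(F3)] For $\eta\in C^\infty$ with $\|\eta\|_r\le\rho$, $G[\eta]$ is a classical pseudodifferential operator of order one, which depends smoothly on parameters when $\eta$ does. Its principal symbol is
\[
\lambda(X,\xi)=\sqrt{(1+|\nabla\eta|^2)|\xi|^2-(\nabla\eta\cdot\xi)^2}\ \ge|\xi| .
\]
See \cite{AM} and the references therein.
\end{enumerate}
After decreasing $\rho$, the maps $\cX$ and $U\mapsto V$ have bounded holomorphic extensions from the ball $\|U\|_r<\rho$ to $H^{r-1}\subset C^3$. Likewise the Taylor coefficient $a:=1+D_tB$ of a solution in this ball satisfies $\frac12\le a\le2$.

\subsection{Wave profiles}

The linear frequencies are $\omega_k=\omega(|k|)$, where $\omega(\tau)=\sqrt{\tau\tanh(h\tau)}$. This function is increasing and strictly concave on $\R_+$; for $h<\infty$ see \cite[Lemma~3.2]{JRSY}. A \emph{shell} is the set of vectors of $\Lambda\setminus\{0\}$ having a given length. We work in one of two configurations, with $\kappa,\ell>0$.
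\begin{enumerate}
\item[(I)] $h\in(0,\infty]$, $\ell\le\kappa<\sqrt3\,\ell$, and $\Lambda$ is generated by $(\kappa,\ell)$ and $(\kappa,-\ell)$.
\item[(II)] $h\in(0,\infty)$, $\kappa^2/\ell^2$ is irrational, and $\Lambda=\kappa\Z\times\ell\Z$.
\end{enumerate}
In both, $\cS=\{(\pm\kappa,\pm\ell)\}$ is a shell, whose frequency we call $\omega_*$. In (I) it is the shell of smallest radius. In (II) every shell has the form $\{(\pm k_1,\pm k_2)\}$. The oblique pair that we shall add to the wave is
\[
U_*(X)=\cos(\ell y)\,\big(\omega_*\cos(\kappa x),\ \sin(\kappa x)\big).
\]

\begin{definition}\label{d:family}
A \emph{small planar family} is a family $(U^\eps)$ of $C^\infty$ data, independent of $y$ and with a fixed period in $x$, such that
\begin{enumerate}
\item $\|U^\eps\|_s=O(\eps)$ for every $s$;
\item for every $M$ there is $R_0$ with $\|(I-\Pi_{R_0})U^\eps\|_0=O(\eps^M)$.
\end{enumerate}
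\end{definition}

Stokes waves of given wavelength and mean depth form such a family. Indeed the classical Lyapunov--Schmidt construction (see \cite{BM}, \cite[Section~2.2]{JRSY}) gives a curve that is analytic in the amplitude $\eps$ in every Sobolev space, and whose Taylor coefficients are trigonometric polynomials. Another example is $\eps U_1$, for any trigonometric polynomial $U_1(x)$.

\subsection{Linearized dynamics}

Let $U$ be a $C^\infty$ solution on $[0,T]$ with $\|U\|_r<\rho$. A variation $(u,v)$ of $(\eta,\psi)$ is best described by Alinhac's good unknown $Y=(u,\chi)$, $\chi=v-Bu$. By (F1), the linearized system with a source $(f_1,f_2)$ becomes \cite[Chapter~4]{Lannes}
\begin{equation}\label{e:lin}
\p_tu+\Div(Vu)-G[\eta]\chi=f_1,\qquad D_t\chi+au=f_2 .
\end{equation}
Let $\|Y\|=\|u\|_{L^2}+\|\chi\|_{1/2}$. By (F3), $\p_tG$ and the symmetric part of $G\,V\cdot\nabla$ have order one, and they vanish on constants. Differentiating $\langle au^2+\chi G\chi\rangle$ in time therefore gives
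\begin{equation}\label{e:energy}
\|Y(t)\|\le C_{U,T}\Big(\|Y(0)\|+\int_0^t\|(f_1,f_2)\|\Big),\qquad 0\le t\le T .
\end{equation}
We also recall \cite[Chapter~VIII]{Taylor} that a classical pseudodifferential operator $P$ of order $m$ and principal symbol $p$ satisfies
\begin{equation}\label{e:osc}
P(be^{i\nu\phi})=\nu^m\,p(X,\nabla\phi)\,be^{i\nu\phi}+O(\nu^{m-1}),\qquad\nu\to\infty .
\end{equation}
This holds uniformly for $(b,\nabla\phi)$ bounded in $C^\infty$ with $|\nabla\phi|$ bounded below.

\section{The small-amplitude normal form}\label{s:nf}

\subsection{Small divisors}

On the range of $\Pi_N$ we use the canonical coordinates $z=(z_k)_{0<|k|\le N}$ defined by
\[
\eta=\sum_k\sqrt{\tfrac{\omega_k}2}\,\big(z_ke^{ik\cdot X}+\text{c.c.}\big),\qquad
\psi=\sum_k\tfrac1{\sqrt{2\omega_k}}\,\big(-iz_ke^{ik\cdot X}+\text{c.c.}\big),
\]
with the Euclidean norm $|z|$. The restriction $H_N$ of $H$ has quadratic part $H_2=\sum\omega_k|z_k|^2$. Its Hamiltonian vector field, $\dot z_k=-i\p H_N/\p\bar z_k$, is $\Pi_N\cX$. The pair $U_*$ corresponds to a vector $e_*$ whose only nonzero entries are equal and indexed by $(\kappa,\pm\ell)$.

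The \emph{momentum} of a monomial $z^\alpha\bar z^\beta$ is $\sum(\alpha_k-\beta_k)k$, and its \emph{divisor} is $\sum(\alpha_k-\beta_k)\omega_k$. The monomial is \emph{balanced} on a shell if $\alpha_k-\beta_k$ sums to zero over that shell. Let $\cM_0$ be the set of monomials with $|\alpha|\ne|\beta|$ that either have degree at most $2$, or have degree $3$ or $4$ and zero momentum.

\begin{lemma}\label{l:basic}
The divisors of monomials in $\cM_0$ are bounded away from zero, uniformly in $N$.
\end{lemma}

\begin{proof}
Let $\tau_0$ be the smallest radius of a shell. The claim is clear if $\alpha=0$ or $\beta=0$. Otherwise, up to conjugation, one wave vector is the sum of $j=2$ or $3$ others, of lengths $\tau_1,\dots,\tau_j$. The divisor is then at least $\sum\omega(\tau_i)-\omega(\sum\tau_i)$. By concavity this is nondecreasing in each $\tau_i$, hence at least $j\omega(\tau_0)-\omega(j\tau_0)>0$.
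\end{proof}

At higher order we use the depth as a parameter, as in \cite{BBHM}. A polynomial lower bound on all nontrivial divisors is impossible, since $\omega_{4k}-2\omega_k$ is exponentially small in $|k|$. It does hold as soon as a low frequency is involved.

\begin{lemma}\label{l:dioph}
Fix $\Lambda$. For almost every $h\in(0,\infty)$ and all $M,R$, there is $C_0$ with the following property. For large $N$, every monomial of degree at most $M$ that is unbalanced on some shell of radius at most $R$ has a divisor of modulus at least $N^{-C_0}$.
\end{lemma}

\begin{proof}
Fix integers $M,R$ and a compact interval $I\subset(0,\infty)$. Let $\cR$ be the set of radii of shells, which is finite in every bounded interval. The divisors in question have the form
\[
f_n(h)=\sum_{\tau\in\cR}n_\tau\sqrt\tau\,\sqrt{\tanh(h\tau)},
\]
where the $n_\tau$ are integers, $\sum|n_\tau|\le M$, and $n_\tau\ne0$ for some $\tau\le R$. The set of all such $n$ is compact for pointwise convergence.

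The functions $f_n$ are holomorphic in $\re h>0$. There $\sqrt\tau\,\p_h\sqrt{\tanh(h\tau)}$ tends to $0$ locally uniformly as $\tau\to\infty$. So $n\mapsto f_n'$ is continuous for locally uniform convergence. No $f_n'$ vanishes identically, because $f_n'(h)\sim2n_\tau\tau^{3/2}e^{-2h\tau}$ as $h\to\infty$, where $\tau$ is the smallest element of the support of $n$.

By compactness there are $j_0$ and $\gamma_0>0$ such that $\max_{1\le j\le j_0}|f_n^{(j)}|\ge\gamma_0$ on $I$ for all $n$. The derivatives of orders $1$ to $j_0+1$ are uniformly bounded. We may thus cut $I$ into a bounded number of intervals, on each of which one of the first $j_0$ derivatives has modulus at least $\gamma_0/2$. The usual sublevel estimate then gives
\[
\big|\{h\in I:\ |f_n(h)|<\gamma\}\big|\le C\gamma^{1/j_0},\qquad 0<\gamma\le1 .
\]
There are $O(N^{2M})$ choices of $n$ supported in $(0,N]$. We take $\gamma=N^{-(2M+1)j_0}$, apply the Borel--Cantelli lemma to dyadic $N$, and let $M$, $R$, $I$ run through countable sets.
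\end{proof}

\subsection{A normal form for waves and particles}

Translations and the reflection act on $z$, on $X$ and on horizontal vectors. For a polynomial in $(z,\bar z)$ whose values are vector fields in $X$, equivariance under translations means that the coefficient of a monomial of momentum $m$ is a constant vector times $e^{im\cdot X}$. We write $V[z]$ for the horizontal velocity of the state with coordinates $z$.

\begin{proposition}\label{p:nf}
Let $M\ge4$ and $C_0>0$. For each large $N$, let $\cM\supset\cM_0$ be a set of monomials of degree at most $M$, stable under conjugation and reflection, whose divisors have modulus at least $N^{-C_0}$. There is $C$, independent of $N$, such that the following objects exist for $|\zeta|\le N^{-C}$. They all respect translations and the reflection, and their Taylor coefficients up to order $M$ are at most $N^C$.
\begin{enumerate}
\item An analytic symplectic change of variables $z=\cT(\zeta)$, tangent to the identity. The derivatives of $\cT^{\pm1}$ of order at most $M+1$ are bounded by $N^C$.
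\item A real polynomial $Z$, made of monomials of degrees $4$ to $M$ that have zero momentum and do not belong to $\cM$, such that
\[
|\nabla(H_N\circ\cT-H_2-Z)|\le N^C|\zeta|^M .
\]
\item Two $\R^2$-valued polynomials $F(\zeta,X)$ and $W(\zeta,X)$ in $(\zeta,\bar\zeta)$, of degree at most $M$ and without constant term, such that $W$ contains no monomial of $\cM$ and
\begin{equation}\label{e:conj}
\big\|\cD F+(I+\p_XF)W-V[\cT\zeta]\circ(\mathrm{Id}+F)\big\|_{C^1_X}\le N^C|\zeta|^{M+1}.
\end{equation}
Here $\cD$ is the derivative along the Hamiltonian vector field of $H_2+Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
The dimension is $O(N^2)$, and $\|U\|_r\le N^C|z|$ on the range of $\Pi_N$. Hence $H_N$ and $z\mapsto V[z]\in C^3$ are holomorphic in $(z,\bar z)$ and bounded on a ball of radius $N^{-C}$. By Cauchy's estimates, their Taylor coefficients and remainders obey bounds polynomial in $N$. Such bounds survive a fixed number of products, derivatives, compositions and divisions by divisors from $\cM$, at the price of increasing $C$. This accounts for all the estimates, and it remains to describe the construction.

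The first two items are Birkhoff's procedure. For $j=3,\dots,M$ in turn, we compose the Hamiltonian with the time-one flow of a homogeneous polynomial of degree $j$. We choose this polynomial so that its Poisson bracket with $H_2$ cancels the monomials of degree $j$ that belong to $\cM$. This is possible because the bracket with $H_2$ multiplies a monomial by $\pm i$ times its divisor. Terms of lower degree are unchanged. The generating polynomials are real and invariant under translations and the reflection, so the symmetries are preserved. All cubic monomials of zero momentum lie in $\cM_0$, so $Z$ starts at degree $4$.

For the third item we replace $V[\cT\zeta]$ by its Taylor polynomial $V_1+\dots+V_M$, at an admissible cost. By equivariance this is a trigonometric polynomial in $X$, with frequencies at most $MN$. Let $\cD_2$ be the derivative along the flow of $H_2$. The vanishing of the terms of degree $j$ in \eqref{e:conj} reads
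\[
W_j+\cD_2F_j=\Gamma_j,
\]
where $\Gamma_j$ is determined by $V_1,\dots,V_j$, by $Z$, and by the $F_i,W_i$ with $i<j$. The operator $\cD_2$ multiplies a monomial by $-i$ times its divisor. We use $F_j$ to account for the monomials of $\Gamma_j$ in $\cM$, and we put the others in $W_j$. Reality and equivariance are preserved.
\end{proof}

\subsection{Computation of the drift}

Since $\cM\supset\cM_0$, we have $W_1=0$, and $W_2$ contains only monomials $\zeta_k\bar\zeta_{k'}$. On the oblique pair, $W_2$ is the classical Stokes drift at the surface.

\begin{lemma}\label{l:drift}
For $\mu\in\mathbb C$ one has $W_2(\mu e_*,X)=|\mu|^2(d(y),0)$, where
\[
d(y)=\frac{\kappa}{2\omega_*}\Big((\kappa^2+\omega_*^4)\cos^2(\ell y)+\ell^2\sin^2(\ell y)\Big).
\]
\end{lemma}

\begin{proof}
We evaluate everything at $\zeta=e^{-i\omega_*t}e_*$ and denote time averages by a bar. Let $(\eta_j,\psi_j)$ be the part of degree $j$ of $\cT\zeta$, and let $\varphi=\kappa x-\omega_*t$. Then
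\[
\eta_1=\omega_*\cos(\ell y)\cos\varphi,\qquad \psi_1=\cos(\ell y)\sin\varphi,\qquad G[0]\psi_1=\omega_*^2\psi_1,
\]
and $V_1=\nabla\psi_1$, $V_2=\nabla\psi_2-\omega_*^2\psi_1\nabla\eta_1$. The first two equations of the induction are $\p_tF_1=V_1$ and $W_2+\p_tF_2=V_2+(F_1\cdot\nabla)V_1$. As $W_2$ does not depend on $t$, they give
\[
F_1=-\omega_*^{-1}\big(\kappa\cos(\ell y)\sin\varphi,\ \ell\sin(\ell y)\cos\varphi\big),\qquad
W_2=\overline{V_2}+\overline{(F_1\cdot\nabla)\nabla\psi_1}.
\]
Since $Z$ has no cubic part, the first equation of \eqref{e:ww} holds at second order. By (F1) it reads
\[
\p_t\eta_2=G[0]\psi_2-G[0](\omega_*^2\eta_1\psi_1)-\Div(\eta_1\nabla\psi_1).
\]
We have $\overline{\eta_1\psi_1}=0$, and $\overline{\eta_1\nabla\psi_1}=(\frac12\omega_*\kappa\cos^2(\ell y),0)$ is divergence free. Hence $\nabla\overline{\psi_2}=0$. The two remaining averages are
\[
-\omega_*^2\,\overline{\psi_1\nabla\eta_1}=\Big(\frac{\kappa\omega_*^3}2\cos^2(\ell y),\,0\Big),\qquad
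\overline{(F_1\cdot\nabla)\nabla\psi_1}=\Big(\frac{\kappa}{2\omega_*}\big(\kappa^2\cos^2(\ell y)+\ell^2\sin^2(\ell y)\big),\,0\Big).
\]
Their sum is $(d(y),0)$.
\end{proof}

The drift is sheared, that is $d'\not\equiv0$, exactly when
\begin{equation}\label{e:shear}
\kappa^2+\omega_*^4\ne\ell^2 .
\end{equation}
This always holds in configuration (I). In configuration (II) it excludes at most one depth.

\section{Growth of Sobolev norms}\label{s:growth}

\subsection{Statement of the result}

\begin{theorem}\label{th:final}
Let $\theta\in(0,\frac14]$, and consider one of the following cases.
\begin{enumerate}
\item[(I)] Configuration {\rm(I)}, with $U^\eps=0$ and $A=1$.
\item[(II)] Configuration {\rm(II)}, with a depth satisfying \eqref{e:shear} and the conclusion of Lemma~\ref{l:dioph}, a small planar family $(U^\eps)$ of period $2\pi/(3\kappa)$, and any $A\ge1$.
\end{enumerate}
There exist $c>0$ and $s_0$ such that, for every $s\ge s_0$, there are $C_s$ and $\eps_s>0$ with the following property. For $0<\eps\le\eps_s$, system \eqref{e:ww} has a $C^\infty$ solution $U$, even in $y$, on an interval $[0,t_*]$ with $t_*\le\eps^{-2A-\theta}$, such that
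\[
\|U(0)-U^\eps\|_{s+\frac12}\le C_s\,\eps^A,\qquad \|U(t_*)\|_s=\eps^{-cs},
\]
and
\begin{equation}\label{e:low}
\|U(t)\|_0\le C_s\,\eps,\qquad\|U(t)\|_r\le\eps^{1/2},\qquad 0\le t\le t_* .
\end{equation}
\end{theorem}

Theorem~\ref{th:main} follows. For part~(1), the dual lattice of any rectangular torus contains vectors $(\kappa,\pm\ell)$ with $\ell\le\kappa<\sqrt3\,\ell$. For part~(2), we define $\kappa$ from the wavelength, pick any $\ell$ with $\kappa^2/\ell^2$ irrational, apply case (II) with $A+1$ in place of $A$, and take $s\ge A/c$.

The rest of the paper proves Theorem~\ref{th:final}. We set
\[
\delta=\eps^A,\qquad T=\delta^{-2}\eps^{-\theta},\qquad K=\eps^{-cs},
\]
and consider the solutions issued from the data
\begin{equation}\label{e:data}
U^\eps+\delta U_*+(0,\varrho),\qquad \varrho\in C^\infty\text{ even in }y,\qquad\|\varrho\|_{s+\frac12}\le\delta .
\end{equation}
They are even in $y$ and have energy $O(\eps^2)$. Assume $c\le1/(8r)$ and $s\ge8r$. As long as $\|U\|_s\le K$ and $\|U\|_r\le\rho$, conservation of energy and interpolation give
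\[
\|U\|_0\le C_s\eps,\qquad \|U\|_r\le(C_s\eps)^{1-r/s}K^{r/s}\le C_s\eps^{3/4}.
\]
By continuity and (F2), when $\eps$ is small each of these solutions therefore exists and satisfies \eqref{e:low} until $\|U\|_s$ first reaches $K$. If this happens for one of them by time $T$, the theorem is proved. So we assume, for contradiction, that
\begin{equation}\label{e:H}
\text{all solutions with data \eqref{e:data} exist on $[0,T]$ and satisfy \eqref{e:low} and $\|U\|_s\le K$ there.}\tag{H}
\end{equation}

From now on $U$ denotes the solution with $\varrho=0$. Define its Lagrangian label $S$ and the distortion $L$ by
\[
D_tS=0,\qquad S(0,X)=x,\qquad L=\max_{0\le t\le T}\ \max_X|\nabla S(t,X)| .
\]
The function $S-x$ is smooth, periodic and even in $y$. The gradient $\nabla S$ never vanishes, and $L\ge1$. We shall derive incompatible lower and upper bounds on $L$.

\subsection{Persistence of the drift}

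We first choose the data of Proposition~\ref{p:nf}.

In case (I) we take $M=4$ and $\cM=\cM_0$.

In case (II) we take an integer $M\ge10A+10$. We pick $R_0\ge|(\kappa,\ell)|$ associated with $M$ by Definition~\ref{d:family}, and set $R=MR_0$. Frequencies are called \emph{low} if $|k|\le R$ and \emph{high} otherwise. We let $\cM$ consist of $\cM_0$ and of the monomials of degree at most $M$ that
\begin{itemize}
\item are unbalanced on some low shell, or
\item are balanced on all low shells, and whose factor in the high variables is $\zeta_k$, $\zeta_k\zeta_{k'}$, or the conjugate of one of these.
\end{itemize}
Divisors of the second kind have modulus at least $\omega(R)$. With Lemmas~\ref{l:basic} and~\ref{l:dioph}, this shows that Proposition~\ref{p:nf} applies in both cases.

We set $N=\eps^{-\sigma}$. We write $f\prec g$ when $|f|\le N^Cg$ for all small $\eps$, with an exponent $C$ that is independent of $\sigma$, $c$ and $s$. Within this subsection $O(g)$ has the same meaning. Only finitely many such exponents occur, including those of Proposition~\ref{p:nf}. We fix $\sigma>0$ so small that $N^C\le\eps^{-1/8}$ for all of them. Then we fix
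\[
c=\min\Big(\frac\sigma2,\ \frac\theta4,\ \frac1{8r}\Big),
\]
and take $s_0\ge8r$ so large that $\sigma(s_0/2-r)\ge M$ and $\theta s_0>4A$.

By \eqref{e:H},
\[
\|(I-\Pi_N)U\|_r\le N^{r-s}K\le\eps^M .
\]
The coordinates $z(t)$ of $\Pi_NU(t)$ satisfy $|z|\prec\eps$. Since $\cX$ and $V$ are Lipschitz from $H^r$ to $H^{r-1}$, $z$ solves Hamilton's equations for $H_N$ up to an error $O(\eps^M)$, and $V=V[z]+O(\eps^M)$ in $C^3$. So $\zeta=\cT^{-1}(z)$ is invariant under the reflection and satisfies
\begin{equation}\label{e:ode}
|\zeta|\prec\eps,\qquad \dot\zeta_k=-i\,\frac{\p(H_2+Z)}{\p\bar\zeta_k}+O(\eps^M)\qquad\text{on }[0,T].
\end{equation}
The map $\Psi_t=\mathrm{Id}+F(\zeta(t),\cdot)$ is a diffeomorphism, $O(\eps)$-close to the identity in $C^2$. The function $\tilde S(t)=S(t)\circ\Psi_t$ is transported by the smooth vector field
\[
\tilde V=(I+\p_XF)^{-1}\big(V\circ\Psi_t-\p_t\Psi_t\big).
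\]
By \eqref{e:conj} and \eqref{e:ode},
\begin{equation}\label{e:Vtilde}
\big\|\tilde V(t)-W(\zeta(t),\cdot)\big\|_{C^1}\prec\eps^M .
\end{equation}

\begin{proposition}\label{p:persist}
Under \eqref{e:H} there is a smooth function $V^\flat(t,x)$, independent of $y$, such that
\[
\tilde V=\big(V^\flat(t,x)+\delta^2d(y),\,0\big)+E,\qquad \sup_{0\le t\le T}\|E(t)\|_{C^1}\le\delta^2\eps^\theta .
\]
\end{proposition}

\begin{proof}
\emph{Case (I).} Here $\delta=\eps$. All monomials of $Z$ are quartic, with $|\alpha|=|\beta|$ and zero momentum. Thus
\[
J=\sum|\zeta_k|^2,\qquad P=\sum k_1|\zeta_k|^2,\qquad H_2+Z
\]
are first integrals of the normal form. By \eqref{e:ode} their time derivatives are $O(\eps^5)$. Since $Z\prec\eps^4$ and $\eps^5T=\eps^{3-\theta}$, the quantities $J$, $P$ and $H_2$ vary by $O(\eps^{3-\theta})$ on $[0,T]$. As $\zeta(0)=\eps e_*+O(\eps^2)$, we obtain on $[0,T]$
\[
\sum(\omega_k-\omega_*)|\zeta_k|^2\prec\eps^{3-\theta},\qquad
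\sum(\kappa-k_1)|\zeta_k|^2\prec\eps^{3-\theta},\qquad
J=\eps^2|e_*|^2+O(\eps^{3-\theta}).
\]
Because $\cS$ is the smallest shell, the first bound controls all modes outside $\cS$. The second then controls the modes $(-\kappa,\pm\ell)$. The two remaining modes are equal by symmetry, and the third relation fixes their modulus. Hence, for some real $\vartheta(t)$,
\[
\zeta(t)=\eps e^{i\vartheta(t)}e_*+O(\eps^{(3-\theta)/2}).
\]
By Lemma~\ref{l:drift} and \eqref{e:Vtilde}, the decomposition holds with $V^\flat=0$ and $\|E\|_{C^1}\prec\eps^{2+(1-\theta)/2}$. This suffices, since $(1-\theta)/2-\frac18\ge\theta$.

\smallskip
\emph{Case (II).} Let $\Lambda^\flat=3\kappa\Z\times\{0\}$, which contains the frequencies of $U^\eps$. Every shell is either contained in $\Lambda^\flat$ or disjoint from it. We split
\[
\zeta=\zeta^\flat+\zeta^*+\zeta^\sharp+\zeta^\infty ,
\]
where $\zeta^\flat$ collects the low modes in $\Lambda^\flat$, $\zeta^*$ the modes in $\cS$, $\zeta^\sharp$ the other low modes, and $\zeta^\infty$ the high modes.

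\smallskip
\emph{Initial sizes.} Let $z^\eps$ be the coordinates of $\Pi_NU^\eps$. By equivariance, $\cT^{-1}(z^\eps)$ is supported in $\Lambda^\flat$. Moreover $\zeta(0)=\cT^{-1}(z^\eps)+\delta e_*+O(\eps\delta)$. Therefore
\[
\zeta^*(0)=\delta e_*+O(\eps\delta),\qquad \zeta^\sharp(0)\prec\eps\delta .
\]
Up to $O(\eps^M)$, $z(0)$ is supported in $|k|\le R_0$. By equivariance again, the Taylor polynomial of degree $M$ of $\cT^{-1}$ maps such vectors to vectors supported in $|k|\le R$. Hence $\zeta^\infty(0)\prec\eps^M$.

\smallskip
\emph{High modes.} A monomial of $Z$ that does not Poisson-commute with $|\zeta^\infty|^2$ contains at least three high variables, by the choice of $\cM$. Thus
\[
\frac{\mathrm d}{\mathrm dt}|\zeta^\infty|^2\prec|\zeta^\infty|^3+\eps^M|\zeta^\infty| .
\]
As long as $|\zeta^\infty|\le\eps^{M/2}$, this gives $|\zeta^\infty|\prec\eps^MT$, which is a strictly better bound. By continuity, on $[0,T]$,
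\begin{equation}\label{e:high}
|\zeta^\infty|\le\eps^{M/2}\le\eps^5\delta^5 .
\end{equation}

\smallskip
\emph{Low shells.} All monomials of $Z$ are balanced on each low shell. So the Euclidean norm of $\zeta$ on each low shell is a first integral of the normal form. By \eqref{e:ode} it varies by $O(\eps^MT)$. Hence, on $[0,T]$,
\begin{equation}\label{e:shells}
|\zeta^*|=\delta|e_*|+O(\eps\delta),\qquad\zeta^\sharp\prec\eps\delta .
\end{equation}

\smallskip
\emph{Absence of backscattering.} We must exclude a transfer from $(\kappa,\pm\ell)$ to $(-\kappa,\pm\ell)$, which would reverse the drift. Let
\[
Q=\sum_{k\in\cS}(\kappa-k_1)|\zeta_k|^2=2\kappa\big(|\zeta_{(-\kappa,\ell)}|^2+|\zeta_{(-\kappa,-\ell)}|^2\big).
\]
Initially $Q\prec\eps^2\delta^2$. By \eqref{e:high}, monomials of $Z$ containing a high variable contribute $O(\eps^5\delta^5)$ to $\dot Q$. Any other monomial of $Z$ is a product of pairs $\zeta_k\bar\zeta_{k'}$ with $|k|=|k'|$. It commutes with $Q$ unless its factor in $\zeta^*$ has nonzero momentum in the $x$ direction. In that event the other factors carry the opposite momentum, so they contain at least one pair. There are two possibilities.
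\begin{itemize}
\item The factor in $\zeta^*$ has degree at least $4$. Then the monomial is $O(\delta^4\eps^2)$.
\item It has degree $2$. Then its momentum in the $x$ direction is $\pm2\kappa\notin3\kappa\Z$, so one of the other pairs comes from $\zeta^\sharp$. By \eqref{e:shells} the monomial is $O(\delta^2(\eps\delta)^2)$.
\end{itemize}
Thus $\dot Q\prec\eps^2\delta^4$, and $Q\prec\eps^{2-\theta}\delta^2$ on $[0,T]$. Together with \eqref{e:shells} and the symmetry in $y$, this gives
\begin{equation}\label{e:pair}
\zeta^*(t)=\delta e^{i\vartheta(t)}e_*+O(\eps^{1-\theta/2}\delta).
\end{equation}

\smallskip
\emph{The drift.} The vector $\zeta^\flat$ is invariant under translations in $y$ and under the reflection. So $W(\zeta^\flat(t),X)$ has the form $(V^\flat(t,x),0)$. Consider the remaining monomials of $W$, measured in $C^1$. Those with a high variable are $O(\eps^5\delta^5)$. The others are balanced on every shell, so they contain a pair from $\zeta^*$ or $\zeta^\sharp$. If their degree is at least $4$, or if that pair comes from $\zeta^\sharp$, they are $O(\eps^2\delta^2)$. What is left is $W_2(\zeta^*,X)$. By \eqref{e:pair} and Lemma~\ref{l:drift} it equals $\delta^2(d(y),0)+O(\eps^{1-\theta/2}\delta^2)$. We conclude with \eqref{e:Vtilde}, since $1-\theta/2-\frac18\ge\theta$.
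\end{proof}

\subsection{From drift to distortion}

We know nothing about the longitudinal flow $V^\flat$, which may be much stronger than the shear. The virial quantity in the next proof is chosen so that $V^\flat$ drops out.

\begin{proposition}\label{p:virial}
Under \eqref{e:H} one has $L\ge c_1\eps^{-\theta/2}$, with $c_1>0$ depending only on $\kappa$, $\ell$ and $h$.
\end{proposition}

\begin{proof}
Let $p=(p_1,p_2)=\nabla\tilde S$. Then $|p|\le2L$ and $(\p_t+\tilde V\cdot\nabla)p_j=-\p_j\tilde V\cdot p$. Set\[
\mathcal I(t)=\langle d'(y)\,p_1p_2\rangle ,
\]
so that $|\mathcal I|\le CL^2$. Integrating by parts,
\[
\dot{\mathcal I}=\Big\langle\big(d'\Div\tilde V+d''\tilde V^y\big)p_1p_2-d'\,(\p_x\tilde V\cdot p)\,p_2-d'\,p_1\,(\p_y\tilde V\cdot p)\Big\rangle ,
\]
where $\tilde V^y$ is the second component of $\tilde V$. We insert the decomposition of Proposition~\ref{p:persist}. The two terms containing $\p_xV^\flat$ cancel, and
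\[
\dot{\mathcal I}\le-\delta^2\langle(d')^2p_1^2\rangle+C\delta^2\eps^\theta L^2 .
\]
Since $\tilde S-x$ is periodic, the mean of $p_1$ in $x$ equals $1$ for every $y$. By the Cauchy--Schwarz inequality, $\langle(d')^2p_1^2\rangle\ge\langle(d')^2\rangle$, which is positive by \eqref{e:shear}. We integrate over $[0,T]$ and use $\delta^2T=\eps^{-\theta}$ to get $\langle(d')^2\rangle\,\eps^{-\theta}\le CL^2$.
\end{proof}

\subsection{From distortion to growth}

We now use \eqref{e:H} with $\varrho\ne0$.

\begin{proposition}\label{p:ripple}
Under \eqref{e:H} one has $\delta\,(L/2)^s\le32K$.
\end{proposition}

\begin{proof}
In this proof $\eps$ is fixed and a frequency $\nu\in2\kappa\mathbb N$ tends to infinity. Constants in $O(\cdot)$ may depend on $\eps$, $s$ and the smooth solution $U$, but not on $\nu$.

\smallskip
\emph{The ripple.} By continuity there are an open interval $I\subset(0,T)$ and a smooth real function $b_0$, even in $y$ with $\langle b_0^2\rangle=1$, such that for $t\in I$ one has $|\nabla S(t)|\ge L/2$ on the image of $\operatorname{supp}b_0$ under the flow of $V$. We take
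\[
\varrho=\delta\,\nu^{-s-\frac12}\,b_0\cos(\nu x).
\]
Then $\|\varrho\|_{s+\frac12}\to\delta/\sqrt2$, so $\varrho$ is admissible in \eqref{e:data} for large $\nu$. Let $U_\nu$ be the corresponding solution, and let $Y=(u,\chi)$ be the good unknown associated with $U_\nu-U$. Thus $u=\eta_\nu-\eta$, $Y(0)=(0,\varrho)$ and $\|u\|_s\le2K$.

By Taylor's formula for $\cX$, $Y$ solves \eqref{e:lin} with a source of norm $O(\|U_\nu-U\|_r^2)$. By \eqref{e:H} and interpolation, this is $O(\|Y\|^{2-2r/s})$. Since $s>2r$ and $\|Y\|$ is bounded, \eqref{e:energy} and Gr\"onwall's lemma give $\|Y\|=O(\nu^{-s})$ on $[0,T]$. The source is therefore $O(\nu^{2r-2s})=o(\nu^{-s})$.

\smallskip
\emph{Geometric optics.} Let $\varpi=\sqrt{a\,\lambda(X,\nabla S)}$. Define smooth functions $\Sigma$ and $b$ by $\Sigma(0)=0$, $b(0)=b_0$ and
\[
D_t\Sigma=\varpi,\qquad
2\,\frac\varpi a\,D_tb+b\,(D_t+\Div V)\frac\varpi a=i\,\big(\p_\xi\lambda(X,\nabla S)\cdot\nabla\Sigma\big)\,b .
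\]
The support of $b$ follows the flow of $V$. Moreover $(D_t+\Div V)(\varpi|b|^2/a)=0$, so the wave action $\langle\varpi|b|^2/a\rangle$ is conserved. Since $\varpi/a\ge\sqrt{|\nabla S|/2}$, we have $\varpi/a\ge\frac14$ on the support of $b$, both at $t=0$ and for $t\in I$. Hence
\begin{equation}\label{e:m}
m(t):=\big\langle\varpi^2|b|^2/a^2\big\rangle^{1/2}\ge\tfrac14,\qquad t\in I .
\end{equation}

Set $\phi_\pm=\nu S\pm\nu^{1/2}\Sigma$. Using $D_tS=0$ and \eqref{e:osc}, we find
\begin{align*}
e^{-i\phi_\pm}(D_t+\Div V)\big(a^{-1}D_t(be^{i\phi_\pm})\big)
&=-\nu\frac{\varpi^2}ab\pm i\nu^{1/2}\Big(2\frac\varpi aD_tb+b\,(D_t+\Div V)\frac\varpi a\Big)+O(1),\\
e^{-i\phi_\pm}\,G[\eta](be^{i\phi_\pm})
&=\nu\,\lambda(X,\nabla S)\,b\pm\nu^{1/2}\big(\p_\xi\lambda(X,\nabla S)\cdot\nabla\Sigma\big)b+O(1).
\end{align*}
By the definitions of $\varpi$ and $b$, the sum of these two lines is $O(1)$. Consequently
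\[
\chi_\nu=\re(be^{i\nu S})\cos(\nu^{1/2}\Sigma),\qquad u_\nu=-a^{-1}D_t\chi_\nu
\]
solve \eqref{e:lin} with $f_1=O(1)$ and $f_2=0$. Their initial values are $\chi_\nu(0)=b_0\cos(\nu x)$ and $u_\nu(0)=O(1)$. Applying \eqref{e:energy} to $Y-\delta\nu^{-s-\frac12}(u_\nu,\chi_\nu)$, we obtain, in $L^2$ and uniformly on $[0,T]$,
\begin{equation}\label{e:u}
\nu^su=\delta f_\nu+o(1),\qquad f_\nu:=\frac\varpi a\,\re(be^{i\nu S})\sin(\nu^{1/2}\Sigma).
\end{equation}

\smallskip
\emph{Lower bound.} Let $q\ge0$ be a nonzero smooth function with compact support in $I$. The oscillating terms in $f_\nu^2$ have phases $2\nu S$, $2\phi_\pm$ and $2\nu^{1/2}\Sigma$. None of them is stationary in $(t,X)$, because $\nabla S\ne0$ and $D_t\Sigma>0$. Thus, by \eqref{e:u},
\[
\int q\,\langle\nu^suf_\nu\rangle\,\mathrm dt\ \longrightarrow\ \frac\delta4\int q\,m^2\,\mathrm dt .
\]
On the other hand, \eqref{e:osc} applied to $|D|^{-s}$ gives $\|f_\nu\|_{-s}\le(\nu L/2)^{-s}(m+o(1))$ for $t\in I$. Since $u$ has zero mean and $\|u\|_s\le2K$, it follows that
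\[
\frac\delta4\int q\,m^2\,\mathrm dt\le2K\,(L/2)^{-s}\int q\,m\,\mathrm dt .
\]
Together with \eqref{e:m}, this is the claimed inequality.
\end{proof}

\subsection{End of the proof}

Propositions~\ref{p:virial} and~\ref{p:ripple} yield
\[
(c_1/2)^s\,\eps^{A-\theta s/2}\le32\,\eps^{-cs}\le32\,\eps^{-\theta s/4}.
\]
Since $\theta s/4>A$, this is false for small $\eps$. So \eqref{e:H} fails. One of the solutions with data \eqref{e:data} therefore reaches the level $\|U\|_s=\eps^{-cs}$ at a first time $t_*\le T$, and it satisfies \eqref{e:low} until then. This proves Theorem~\ref{th:final}.\qed

\end{document}
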